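\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\kett}[1]{|#1\rangle\!\rangle}
\newcommand{\bbra}[1]{\langle\!\langle#1|}

\begin{document}

\begin{center}
{\bf Cost analysis of forward-only quantum algorithms for time reversal\\
and eigenvalue transformations of unknown Hamiltonians}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
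\end{center}

\centerline{\bf Abstract}

In this paper, we determine how the cost of implementing a function $g(H)$ of an unknown $d\times d$ Hamiltonian grows with $d$ when $H$ can only be run forward in time. For unimodular $C^1$ functions $g$ there are exactly two possibilities. If the Pick kernel of $g$ is positive semidefinite, the cost is bounded independently of $d$. Otherwise it is of order $d^2$ for every sufficiently small fixed error. This holds for continuous-time and for discrete queries. In particular, approximately reversing the evolution for time $t$ takes forward evolution time of order $td^2$, with asymptotically sharp constant $1$, and $e^{-itf(H)}$ has dimension-free cost for all $t>0$ if and only if $f$ is operator monotone. The lower bound comes from an entropy inequality for a transport system, which is obtained by Fourier transforming the algorithm in the variable $H$.

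\section{Introduction}

The problems considered in this paper concern a quantum system of dimension $d$ whose Hamiltonian $H$ is unknown. We may let the system evolve under $H$, and interleave the evolution with arbitrary known operations on the system and an ancilla. The task is to apply a prescribed function $g(H)$ to an input state. Typical targets are the reversed evolution $e^{itH}$, the evolution $e^{-itf(H)}$ with a modified spectrum, and a fractional power of an unknown gate. When both directions of time are available, such functions can be implemented at a cost independent of $d$ \cite{SMM,GSLW,OKTM}. A physical device, however, usually provides only the forward direction.

Most of what is known about the cost of forward access concerns the inverse of a discrete gate $U$. It can be implemented exactly with $O(d^2)$ queries \cite{CMLZW}. Odake, Yoshida and Murao \cite{OYM} showed that $d^2$ queries are necessary for exact inversion. Their method differentiates the circuit and applies to general transformations, but only to exact algorithms. Chen, Yu and Zhang \cite{CYZ} used representation theory to prove an $\Omega(d^2)$ bound at constant error for $U^{-1}$ and for negative powers of $U$. They asked for a general method giving such robust bounds for other transformations. The dependence on the precision at fixed $d$ is studied in \cite{ZChen}.

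In continuous time an algorithm may make arbitrarily many short queries, and only their total duration is counted. Allen, Caro, Chen, Gur and Lowe \cite{ACCGL} proved that time reversal is a resource in this model, extending the work of Tang and Wright \cite{TW} on amplitude estimation. They left open the extension of the $\Theta(d^2)$ bound for inversion to continuous time.

Our first goal is to solve this problem. We show that reversal for time $t$ costs at least $(1-\eta)td^2$ for any $\eta>0$, once the error is below a threshold independent of $d$. Our second goal is to classify all eigenvalue transformations in both query models. We find that each has either bounded cost or cost $\Theta(d^2)$, and that a single positivity condition decides between the two. This answers the question of \cite{CYZ} for functions of the oracle. It shows, for example, that $e^{-it\sqrt H}$ needs no time reversal, while $e^{-itH^2}$ and $\sqrt U$ have the same order of cost as inversion.

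The new ingredient is the lower bound. We regard the state of the algorithm as a function of $H$ and take its Fourier transform. A query then solves a symmetric hyperbolic system, the other gates act pointwise, and a bounded entropy can only increase. One-sided Fourier support in scalar variables is used in \cite{ACCGL}, and the positivity behind our entropy is the complete positivity exploited in \cite{OYM}. The matching algorithms are assembled from known tools. Two issues are not resolved here: our error threshold is small and depends on $g$, whereas the bound of \cite{CYZ} for $U^{-1}$ covers large errors, and we do not determine the sharp constant in front of $d^2$ for general $g$.

Section~\ref{sec:models} describes the models and states the main theorem. The lower bound is proved in Section~\ref{sec:lower} and the upper bounds in Section~\ref{sec:upper}. Section~\ref{sec:appl} treats time reversal, operator monotone functions and fractional powers, and Section~\ref{sec:concl} concludes. Uncontrolled queries are handled in Appendix A.

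\section{Forward query models and the Pick kernel}
\label{sec:models}

Let $I$ be a compact interval with nonempty interior, and let $r=\max_{x\in I}|x|$. A Hermitian matrix $H$ on $\mathsf S=\mathbb C^d$ is \emph{admissible} if its spectrum lies in $I$. The target is a function $g\in C^1(I)$ with $|g|=1$. We write $\|\cdot\|$ for the operator norm of a matrix and the Hilbert space norm of a vector, and $\|g'\|_\infty$ for the maximum of $|g'|$ on $I$. Inner products are antilinear in the first argument.

An algorithm uses a finite-dimensional ancilla $\mathsf A$ of any size, prepared in a state $|0\rangle$. It is a circuit
\begin{equation}\label{circuit}
W(H)=V_NO_N(H)V_{N-1}\cdots O_1(H)V_0,\qquad
O_j(H)=o_j(H)\otimes\Pi_j+\id\otimes(\id-\Pi_j).
\end{equation}
The unitaries $V_j$ on $\mathsf S\otimes\mathsf A$ and the orthogonal projections $\Pi_j$ on $\mathsf A$ do not depend on $H$. Thus queries may be controlled. Measurements, randomness and operations conditioned on them are included by enlarging $\mathsf A$. We consider two kinds of queries.

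\begin{itemize}
\item Continuous model. Here $o_j(x)=e^{-i\tau_jx}$ with $\tau_j>0$. The cost is the total evolution time $T=\sum_j\tau_j$, and $N$ is unrestricted.

\item Discrete model. Every query is made to the same unitary $U=c(H)$, where
\[
o_j(x)=c(x):=\frac{1-ix/2}{1+ix/2},
\]
and the cost is $T=N$. Since $c$ parametrizes the unit circle without $-1$, this is the usual model for an unknown unitary with spectrum in the arc $c(I)$. Any proper closed arc has this form after a rotation.
\end{itemize}

The ancilla is discarded at the end. The \emph{error} is the supremum, over admissible $H$, of one half of the diamond distance between the resulting channel and $\rho\mapsto g(H)\rho\, g(H)^\dagger$. In either model, $C_d(g,\ep)$ denotes the infimum of the cost over algorithms with error at most $\ep\in(0,1)$.

For a $C^1$ function $q$, let $q[x,y]=(q(x)-q(y))/(x-y)$, with $q[x,x]=q'(x)$, and set
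\begin{equation}\label{kernel}
K_q(x,y)=i\,\overline{q(x)}\,q[x,y].
\end{equation}
The \emph{Pick kernel} of $g$ is $K_g(x,y)=i\,(1-\overline{g(x)}g(y))/(x-y)$. It is continuous and Hermitian, and $|K_g(x,x)|=|g'(x)|$. We measure its negative part by
\begin{equation}\label{delta}
\delta(g)=\sup\Big\{-\sum_{j,k}\overline{w_j}K_g(y_j,y_k)w_k:\ y_j\in I,\ w_j\in\mathbb C,\ \sum_j|w_j|\le1\Big\},
\end{equation}
where the sums are finite. Then $\delta(g)\ge0$, with equality if and only if $K_g$ is positive semidefinite.

\begin{thm}\label{thm:main}
The following statements hold in both models.
\begin{itemize}
\item[(i)] If $\delta(g)=0$, then $C_d(g,\ep)\le(5+r^2)\|g'\|_\infty/\ep$ for all $d$ and $\ep$.
\item[(ii)] If $\delta(g)>0$, then for every $\eta>0$ there are $\ep_0>0$ and $d_0$ such that
\[
C_d(g,\ep)\ge(\delta(g)-\eta)\,d^2\qquad\text{for }\ep\le\ep_0,\ d\ge d_0 .
\]
\item[(iii)] In all cases $C_d(g,\ep)\le Cd^2/\ep$, where $C$ depends only on $g$ and $I$.
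\end{itemize}
\end{thm}

\section{Lower bound on the cost}
\label{sec:lower}

We run the algorithm on one half of a maximally entangled state, with $H$ distributed around a fixed matrix, and we will show that
\begin{itemize}
\item a bounded entropy is nondecreasing along every algorithm, whatever its cost (Lemma~\ref{lem:entropy});
\item the target $g(H)$ lowers this entropy by a constant, and an ancilla produced at cost $T$ restores at most about $T/d^2$ (Proposition~\ref{prop:lower}).
\end{itemize}

\subsection{The algorithm in transport form}

Let $\mathsf R=\mathbb C^d$ be a reference register. For a matrix $M$, put $\kett{M}=\sum_{a,b}M_{ab}|a\rangle|b\rangle\in\mathsf S\otimes\mathsf R$. Fix a Hilbert--Schmidt orthonormal basis $X_1,\dots,X_{d^2}$ of the Hermitian matrices. A bar on a matrix denotes entrywise conjugation. We have
\begin{equation}\label{complete}
\sum_\mu X_\mu\otimes\overline{X_\mu}=\kett{\id}\bbra{\id},\qquad
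\sum_\mu(X_\mu)_{ab}(X_\mu)_{ce}=\delta_{ae}\delta_{bc},\qquad
(\id\otimes\overline{X_\mu})\kett{M}=\kett{MX_\mu}.
\end{equation}
The middle identity holds in every orthonormal basis of $\mathbb C^d$.

The circuit \eqref{circuit} is defined for every Hermitian $H$. Denote by $\partial_Z$ the derivative in a Hermitian direction $Z$. Duhamel's formula and the identity $c(H)=2(\id+iH/2)^{-1}-\id$ give
\begin{equation}\label{lip}
\|\partial_Ze^{-isH}\|\le|s|\,\|Z\|,\qquad \|\partial_Zc(H)\|\le\|Z\|,\qquad \|\partial_ZW(H)\|\le T\|Z\|.
\end{equation}
The higher derivatives of these functions are bounded as well, so multiplication by them preserves Schwartz functions of $H$.

Write $H=\sum h_\mu X_\mu$ and $\Xi=\sum\xi_\mu X_\mu$. For a Schwartz function $\Psi$ with values in $\mathsf S\otimes\mathsf R\otimes\mathsf A$, define
\[
\widehat\Psi(\Xi)=(2\pi)^{-d^2/2}\int e^{i\tr(H\Xi)}\Psi(H)\rd H .
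\]
Under this transform $i\partial_{h_\mu}$ becomes $\xi_\mu$, and multiplication by $iH$ on $\mathsf S$ becomes $\mT=\sum_\mu X_\mu\partial_{\xi_\mu}$. Hence the transform $f(s,\Xi)$ of $e^{-isH}\Psi$ solves
\begin{equation}\label{transport}
\partial_sf+\mT f=0 .
\end{equation}
Let $F(\Xi)$ be a Hermitian operator on $\mathsf R$. Suppose that $F$ is smooth near the support of $f$, and that $F$ and its first derivatives are bounded on that support. Integration by parts gives
\begin{equation}\label{energy}
-2\operatorname{Re}\int\langle f,F\mT f\rangle\rd\Xi=\int\langle f,(\mD F)f\rangle\rd\Xi,\qquad
\mD F:=\sum_\mu X_\mu\otimes\partial_{\xi_\mu}F .
\end{equation}

For $m\in\mathbb R$, let $\mC_m$ be the space of Schwartz functions $\Psi$ such that $\widehat\Psi$ is supported in $\{\Xi\ge-m\id\}$.

\begin{lemma}[Propagation of the support]\label{lem:support}
For $s\ge0$, multiplication by $e^{-isH}$ or by $(\id+iH/2)^{-1}$ preserves $\mC_m$, and multiplication by $e^{isH}$ maps $\mC_m$ into $\mC_{m+s}$. For any real $s$, multiplication by a matrix entry of $e^{-isH}$ maps $\mC_m$ into $\mC_{m+|s|}$.
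\end{lemma}

\begin{proof}
Fix a unit vector $e\in\mathsf S$. Let $\vartheta$ be a smooth, bounded, nonincreasing function with bounded derivative, which is positive on $(-\infty,-m)$ and zero elsewhere. The scalar function $F=\vartheta(\langle e,\Xi e\rangle)$ satisfies $\mD F=\vartheta'\,ee^\dagger\le0$. By \eqref{transport} and \eqref{energy}, the nonnegative quantity $\int F\|f\|^2\rd\Xi$ is nonincreasing in $s$. It vanishes at $s=0$, so it vanishes for all $s\ge0$. Since $e$ is arbitrary, $e^{-isH}$ preserves $\mC_m$. The claim for the resolvent follows from
\[
(\id+iH/2)^{-1}=\int_0^\infty e^{-s}e^{-isH/2}\rd s .
\]

For $e^{isH}$ the equation is $\partial_sf=\mT f$, and
\[
\frac{\rd}{\rd s}\int\vartheta(\langle e,\Xi e\rangle+s)\|f\|^2\rd\Xi
=\int\vartheta'(\langle e,\Xi e\rangle+s)\,\langle f,(\id-ee^\dagger)f\rangle\rd\Xi\le0 .
\]
Thus $f$ vanishes where $\langle e,\Xi e\rangle<-m-s$. For the entry $(a,b)$, apply these results to $|b\rangle\otimes\Psi$, with $H$ acting on the new factor, and take the component along $|a\rangle$.
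\end{proof}

\subsection{An entropy inequality}

For $\lambda>0$ and $y>-\lambda$, let
\[
\varphi(y)=\frac{\lambda y}{\lambda+y}=y-\frac{y^2}{\lambda+y}=\lambda-\frac{\lambda^2}{\lambda+y}.
\]
Then
\begin{equation}\label{phi}
y-\frac{2y^2}{\lambda}\le\varphi(y)\le y,\qquad|\varphi(y)|\le\lambda\qquad\text{for }y\ge-\lambda/2 .
\end{equation}
For $\Psi\in\mC_{\lambda d/2}$ we define the entropy
\[
\mE(\Psi)=\int\big\langle\widehat\Psi,\varphi(\overline\Xi/d)\,\widehat\Psi\big\rangle\rd\Xi ,
\]
where $\varphi(\overline\Xi/d)$ acts on the reference $\mathsf R$.

\begin{lemma}\label{lem:entropy}
Let $m\le\lambda d/2$ and $\Psi\in\mC_m$. For every algorithm in either model, $W\Psi\in\mC_m$ and $\mE(W\Psi)\ge\mE(\Psi)$.
\end{lemma}

\begin{proof}
The gates $V_j$ do not depend on $H$ and do not act on $\mathsf R$, so they preserve $\mC_m$ and $\mE$. Also $\mE(\Psi)=\mE(\Pi_j\Psi)+\mE((\id-\Pi_j)\Psi)$. It is therefore enough to treat one uncontrolled query. Lemma~\ref{lem:support} shows that a query preserves $\mC_m$.

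Put $F=\varphi(\overline\Xi/d)$ and $B=(\lambda\id+\overline\Xi/d)^{-1}$. Then $\partial_{\xi_\mu}F=(\lambda^2/d)B\overline{X_\mu}B$, and \eqref{complete} gives
\begin{equation}\label{positive}
\mD F=\frac{\lambda^2}{d}\,(\id\otimes B)\kett{\id}\bbra{\id}(\id\otimes B)\ge0 .
\end{equation}
In the continuous model, \eqref{transport}, \eqref{energy} and \eqref{positive} show that $\mE(e^{-isH}\Psi)$ is nondecreasing for $s\ge0$.

In the discrete model, let $f$ be the transform of $(\id+iH/2)^{-1}\Psi\in\mC_m$. The transforms of $\Psi$ and $c(H)\Psi$ are $f+\frac12\mT f$ and $f-\frac12\mT f$. Hence
\[
\mE(c(H)\Psi)-\mE(\Psi)=-2\operatorname{Re}\int\langle f,F\mT f\rangle\rd\Xi=\int\langle f,(\mD F)f\rangle\rd\Xi\ge0 .\qedhere
\]
\end{proof}

\begin{rem}
A discrete query is one step of the implicit midpoint rule for \eqref{transport}, which is why the two models obey the same inequality. The linear weight $\overline\Xi/d$ would also give a monotone quantity. It is unbounded, however, and would not be stable under a fixed error. The function $\varphi$ is bounded on the relevant range and still satisfies \eqref{positive}.
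\end{rem}

\subsection{The entropy of the target}

Fix a unitary $d\times d$ matrix $\Theta$. If $H$ has eigenvalues $x_a$ and orthonormal eigenvectors $e_a$, set $\theta_a=\langle e_a,\Theta e_a\rangle$ and
\begin{equation}\label{Q}
\mQ_q(H)=\frac1{d^2}\operatorname{Re}\sum_{a,b=1}^d\overline{\theta_a}\,K_q(x_a,x_b)\,\theta_b .
\end{equation}
The sum of $\theta_a$ over an eigenspace does not depend on the basis, so $\mQ_q$ is well defined.

\begin{lemma}\label{lem:Q}
(a) On admissible matrices, $\mQ_g$ has a modulus of continuity in the operator norm that is independent of $d$ and $\Theta$.

(b) Let $q$ be a trigonometric polynomial and $u(H)=d^{-1/2}\kett{q(H)\Theta}$. Then
\[
\frac1d\operatorname{Re}\sum_\mu\big\langle u,(\id\otimes\overline{X_\mu})\,i\partial_{h_\mu}u\big\rangle=\mQ_q(H).
\]
\end{lemma}

\begin{proof}
(a) Since $|\theta_a|\le1$, a uniform change of the kernel changes \eqref{Q} by at most the same amount. By the Weierstrass theorem it suffices to consider a kernel $x^ky^l$. For this kernel the normalized double sum is $\overline{d^{-1}\tr(H^k\Theta)}\cdot d^{-1}\tr(H^l\Theta)$. This is Lipschitz on $\{\|H\|\le r\}$, with a constant depending only on $k$, $l$ and $r$.

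(b) Work in the eigenbasis of $H$. By the Daleckii--Krein formula \cite{Bhatia}, the matrix $M_\mu=i\,q(H)^\dagger\partial_{X_\mu}q(H)$ has entries $K_q(x_a,x_b)(X_\mu)_{ab}$. By \eqref{complete},
\begin{align*}
d\sum_\mu\big\langle u,(\id\otimes\overline{X_\mu})\,i\partial_{h_\mu}u\big\rangle
&=\sum_\mu\tr(M_\mu\Theta X_\mu\Theta^\dagger)\\
&=\sum_{a,b,c,e}K_q(x_a,x_b)\,\Theta_{bc}\overline{\Theta_{ae}}\sum_\mu(X_\mu)_{ab}(X_\mu)_{ce}
=\sum_{a,b}K_q(x_a,x_b)\,\theta_b\overline{\theta_a}.\qedhere
\end{align*}
\end{proof}

For an algorithm $W$ and an admissible $H$, put
\[
\psi(H)=W(H)\big(d^{-1/2}\kett{\Theta}\otimes|0\rangle\big),\qquad u_g(H)=d^{-1/2}\kett{g(H)\Theta}.
\]
The \emph{infidelity} at $H$ is $\|(\id-u_gu_g^\dagger)\psi\|^2$. It is at most one half of the diamond distance at $H$.

\begin{prop}\label{prop:lower}
Let $J$ be a compact interval in the interior of $I$. For all large $d$, let $H_d$ be a Hermitian matrix with spectrum in $J$ and let $\Theta=\Theta_d$ be unitary. Assume that $\mQ_g(H_d)\to-\delta_0<0$. For every $\eta>0$ there are $\sigma,\ep_0>0$ and $d_0$ with the following properties. The closed $3\sigma$-neighborhood of $J$ lies in the interior of $I$. If $d\ge d_0$, every algorithm with infidelity at most $\ep_0$ on
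\[
\Omega_d=\{H:\ \|H-H_d\|\le3\sigma,\ |\tr(H-H_d)|\le\sqrt d\,\}
\]
has cost $T\ge(\delta_0-\eta)d^2$.
\end{prop}

\begin{proof}
We prove the bound with $6\eta$ in place of $\eta$, and may assume $6\eta<\delta_0$. Below, $o(1)$ refers to $d\to\infty$ and is uniform over all algorithms.

\emph{Step 1: the parameters.} By Lemma~\ref{lem:Q}(a), choose $\sigma$ so small that the condition on $J$ holds and $\mQ_g\le-\delta_0+\eta$ on $\Omega_d$ for large $d$. Put
\[
R=2/\sigma,\qquad\lambda=\max(4R,\,2R^2/\eta).
\]
Next choose $\ep_0,\kappa>0$ so small that $\beta:=\sqrt{\ep_0}+2\kappa$ satisfies
\begin{equation}\label{small}
\beta<1,\qquad2\lambda\beta\le\eta,\qquad2\delta_0\beta\le\eta,\qquad\kappa(1+\|g'\|_\infty)\le\eta .
\end{equation}
Extend the phase of $g$ to a periodic $C^1$ function and take a Fej\'er mean of the extended $g$. This gives a trigonometric polynomial $q(x)=\sum_kq_ke^{-is_kx}$ such that $|q|\le1$ on $\mathbb R$ and $|q-g|,|q'-g'|\le\kappa$ on $I$. The numbers $L=\sum|q_k||s_k|$ and $s_*=\max|s_k|$ do not depend on $d$. By \eqref{kernel}, $|K_q-K_g|\le\kappa(1+\|g'\|_\infty)$ on $I^2$ and $|K_q|\le L$ on $\mathbb R^2$. Therefore
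\begin{equation}\label{Qq}
\mQ_q\le-\delta_0+2\eta\ \text{ on }\Omega_d,\qquad|\mQ_q|\le L\ \text{ everywhere}.
\end{equation}

\emph{Step 2: the initial state.} Let $G$ be a GUE matrix, with density proportional to $\exp(-\frac d2\tr G^2)$. We use the standard fact that $\|G\|\to2$ in probability \cite{AGZ}. Also $\tr G$ has variance $1$. Let $\gamma(H)$ be the positive, $L^2$-normalized multiple of $\exp(-d\tr(H-H_d)^2/(4\sigma^2))$. Then $\gamma^2$ is the density of $H_d+\sigma G$. Moreover, $\widehat\gamma(\Xi)$ is a positive multiple of $e^{i\tr(H_d\Xi)}\exp(-\sigma^2\tr\Xi^2/d)$, so $|\widehat\gamma|^2$ is the density of $dG/(2\sigma)$.

Take a smooth even cutoff $0\le\zeta\le1$ that equals $1$ for $\|\Xi\|\le3d/(2\sigma)$ and $0$ for $\|\Xi\|\ge Rd$. Define $\omega$ by $\widehat\omega=\zeta\widehat\gamma/\|\zeta\widehat\gamma\|_{L^2}$. It is a real Schwartz function, $|\widehat\omega|^2$ is even, and $\|\omega-\gamma\|_{L^2}=o(1)$. In particular,
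\begin{equation}\label{conc}
\int_{\Omega_d^c}\omega^2\rd H=o(1).
\end{equation}
The state $\Psi_0=\omega\,d^{-1/2}\kett{\Theta}\otimes|0\rangle$ belongs to $\mC_{Rd}$, and $\mathsf R$ is maximally mixed in $d^{-1/2}\kett{\Theta}$. By \eqref{phi} and evenness,
\[
\mE(\Psi_0)=\int|\widehat\omega|^2\,\frac1d\tr\varphi(\overline\Xi/d)\rd\Xi\ge-\frac{2R^2}{\lambda}\ge-\eta .
\]
By Lemma~\ref{lem:entropy}, the output $\Psi_1=W\Psi_0=\omega\psi$ satisfies
\begin{equation}\label{out}
\Psi_1\in\mC_{Rd},\qquad\mE(\Psi_1)\ge-\eta .
\end{equation}

\emph{Step 3: projection onto the target.} Let $u=d^{-1/2}\kett{q(H)\Theta}$ and $b=(u^\dagger\otimes\id)\psi\in\mathsf A$. Both have norm at most $1$. Define
\[
\Psi_2=uu^\dagger\Psi_1=\omega\,u\otimes b .
\]
Each entry of $uu^\dagger$ is a linear combination of products of an entry of $e^{-is_kH}$ and an entry of $e^{is_lH}$. Lemma~\ref{lem:support} gives $\Psi_2\in\mC_{Rd+2s_*}$, and this space is contained in $\mC_{\lambda d/2}$ for large $d$.

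We have $\|\psi-u\otimes b\|\le1$ for all $H$. On $\Omega_d$ we have $\|u-u_g\|\le\kappa$, and hence
\begin{equation}\label{close}
\|\psi-u\otimes b\|\le\sqrt{\ep_0}+\|uu^\dagger-u_gu_g^\dagger\|\le\beta,\qquad\|b\|\ge1-\beta .
\end{equation}
With \eqref{conc} this gives $\|\Psi_1-\Psi_2\|_{L^2}\le\beta+o(1)$. Since $|\varphi|\le\lambda$ on the relevant range, \eqref{out} and \eqref{small} imply
\begin{equation}\label{below}
\mE(\Psi_2)\ge\mE(\Psi_1)-2\lambda\|\Psi_1-\Psi_2\|_{L^2}\ge-2\eta-o(1).
\end{equation}

\emph{Step 4: the entropy of the projected state.} The inequality $\varphi(y)\le y$ and Plancherel's theorem give
\[
\mE(\Psi_2)\le\frac1d\operatorname{Re}\sum_\mu\int\big\langle\Psi_2,\overline{X_\mu}\,i\partial_{h_\mu}\Psi_2\big\rangle\rd H ,
\]
with $\overline{X_\mu}$ acting on $\mathsf R$. We differentiate the three factors of $\Psi_2=\omega\,u\otimes b$ in turn.

The derivative of $\omega$ gives a purely imaginary term, because $\omega$ is real. The derivative of $u$ gives $\int\omega^2\|b\|^2\mQ_q\rd H$ by Lemma~\ref{lem:Q}(b). For the derivative of $b$, note that
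\[
\langle u,\overline{X_\mu}u\rangle=\tr(ZX_\mu),\qquad Z=Z(H):=d^{-1}\Theta^\dagger q(H)^\dagger q(H)\Theta,\qquad\|Z\|\le1/d .
\]
The sum over $\mu$ is thus a single directional derivative, and the term equals
\[
\frac1d\operatorname{Re}\int\omega^2\,\langle b,i\partial_Zb\rangle\rd H .
\]
By \eqref{lip}, $\|\partial_Zb\|\le\|\partial_Zu\|+\|\partial_ZW\|\le(L+T)/d$. Using \eqref{small}, \eqref{Qq}, \eqref{conc} and \eqref{close}, we obtain
\begin{equation}\label{above}
\mE(\Psi_2)\le-(\delta_0-2\eta)(1-\beta)^2+\frac{L+T}{d^2}+o(1)\le-\delta_0+3\eta+\frac T{d^2}+o(1).
\end{equation}
Comparing \eqref{below} with \eqref{above} gives $T/d^2\ge\delta_0-5\eta-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
We may assume $\eta<\delta(g)$. By continuity of $K_g$, there are points $y_j$ in the interior of $I$ and nonzero weights $w_j$ with $\sum|w_j|=1$ such that
\[
\delta_0:=-\sum_{j,k}\overline{w_j}K_g(y_j,y_k)w_k>\delta(g)-\eta/2 .
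\]
Choose multiplicities $n_j$ with $\sum n_j=d$ and $n_j/d\to|w_j|$. Let $H_d$ and $\Theta_d$ be diagonal, with entries $y_j$ and $w_j/|w_j|$ on the $j$-th block of size $n_j$. Then $\mQ_g(H_d)\to-\delta_0$ by \eqref{Q}. Apply Proposition~\ref{prop:lower} with $\eta/2$.
\end{proof}

\section{Algorithms attaining the bounds}
\label{sec:upper}

We use generalized quantum signal processing \cite{MW} in the following form. Let $P$ be a polynomial of degree $n$ with $|P|\le1$ on the unit circle. Then $n$ controlled queries to $U$, and no query to $U^{-1}$, implement $|0\rangle v\mapsto|0\rangle P(U)v+|1\rangle Q(U)v$, where $|P|^2+|Q|^2=1$ on the circle.

Suppose that $U=z(H)$, where $z(x)$ is $c(x)$ or $e^{-i\tau x}$. If $|P(z(x))-g(x)|\le\beta$ on $I$, then $\|Q(U)\|^2\le2\beta$. Consequently,
\begin{equation}\label{qsp}
\text{this circuit implements }g(H)\text{ with error at most }\tfrac12(2\beta+2\beta)=2\beta .
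\end{equation}

\subsection{Positive semidefinite kernels}

The next lemma is the realization argument of Pick interpolation \cite{AM}, followed by Fej\'er summation. The vectors $a(z)$ in its proof are the catalysts of \cite{BJY}, whose relation to quantum signal processing is developed in \cite{Laneve}.

\begin{lemma}\label{lem:poly}
Let $E$ be a subset of the unit circle and let $G$ be a unimodular function on $E$. Suppose that $1-\overline{G(z)}G(w)=(1-\bar zw)k(z,w)$ for a positive semidefinite kernel $k$ on $E$. For every $M\ge1$ there is a polynomial $P_M$ of degree less than $M$, bounded by $1$ on the closed disc, such that
\[
|P_M(z)-G(z)|\le2k(z,z)/M\qquad(z\in E).
\]
\end{lemma}

\begin{proof}
Write $k(z,w)=\langle a(z),a(w)\rangle$ in a Hilbert space. The families $(1,za(z))$ and $(G(z),a(z))$ have the same Gram matrix. So there is a partial isometry $S=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ that maps the first family to the second, while $S^\dagger$ maps the second to the first. Omitting the argument $z$, we have
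\[
G=A+zBa,\qquad C=(\id-zD)a,\qquad GB^\dagger+D^\dagger a=za .
\]
The last equation says that $zBv=G\langle a,(\id-zD)v\rangle$ for every vector $v$.

For $|\zeta|<1$, put $v_\zeta=(\id-\zeta D)^{-1}C$ and $\Gamma(\zeta)=A+\zeta Bv_\zeta$. Since $S(1,\zeta v_\zeta)=(\Gamma(\zeta),v_\zeta)$ and $\|S\|\le1$, we have $|\Gamma|\le1$. At $z\in E$, the Taylor polynomial of $\Gamma$ of degree $n$ equals
\[
A+zB\sum_{j=0}^{n-1}(zD)^j(\id-zD)a=G-zB(zD)^na=G-G\langle a,(\id-zD)(zD)^na\rangle .
\]
Let $P_M$ be the average of these polynomials over $0\le n<M$. It is a Fej\'er mean of $\Gamma$, so it is bounded by $1$. The sum telescopes to
\[
G-P_M=M^{-1}G\,\langle a,(\id-(zD)^M)a\rangle ,
\]
which proves the estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\ell=\|g'\|_\infty$. We may assume $\ell>0$. For $\tau>0$, a direct calculation gives
\begin{equation}\label{cayley}
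1-\overline{g(x)}g(y)=\big(1-\overline{c(\tau x)}c(\tau y)\big)\cdot\frac1\tau\,\overline{(1+i\tau x/2)}\,K_g(x,y)\,(1+i\tau y/2).
\end{equation}
Lemma~\ref{lem:poly} therefore provides polynomials with
\begin{equation}\label{approx}
|P_M(c(\tau x))-g(x)|\le\frac{2\ell\,(1+\tau^2r^2/4)}{M\tau}\qquad(x\in I).
\end{equation}
In the discrete model take $\tau=1$ and $M=\lceil(4+r^2)\ell/\ep\rceil$, and apply \eqref{qsp}.

In the continuous model take $T=5\ell/\ep$ and $\tau=T/M$. We have $c(\tau x)=e^{-i\tau x}+O(\tau^3)$ on $I$, and $|P_M'|\le M$ on the disc by Bernstein's inequality. Hence
\[
|P_M(e^{-i\tau x})-g(x)|\le2\ep/5+O(\tau^2),
\]
which is at most $\ep/2$ for large $M$. Apply \eqref{qsp} with fewer than $M$ queries of duration $\tau$.
\end{proof}

\subsection{General kernels}

We recall two known ways of inverting a query. In the discrete model, $U^{-1}$ can be implemented exactly, up to a global phase, with $O(d^2)$ queries \cite{CMLZW}. In the continuous model we use group averaging \cite{WRJB}. The $d^2$ Weyl operators $V$ on $\mathbb C^d$ satisfy
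\begin{equation}\label{weyl}
\sum_VVHV^\dagger=d\,(\tr H)\,\id .
\end{equation}
The Lie--Trotter formula then gives, uniformly for $\|H\|\le r$,
\begin{equation}\label{reverse}
\lim_{n\to\infty}\Big(\prod_{V\ne\id}Ve^{-itH/n}V^\dagger\Big)^n=e^{-itd\tr H}\,e^{itH}.
\end{equation}
Thus $e^{itH}$ can be implemented to any accuracy by uncontrolled queries of total duration $(d^2-1)t$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $z(x)=c(x)$ in the discrete model and $z(x)=e^{-ix/r}$ in the continuous model. Extend $g\circ z^{-1}$ from the arc $z(I)$ to a Lipschitz function on the circle that is bounded by $1$. Convolution with the Jackson kernel gives a Laurent polynomial $z^{-n}P(z)$, bounded by $1$ and within $\ep/4$ of this function, with $\deg P\le2n$ and $n=O(1/\ep)$. By \eqref{qsp}, $2n$ queries implement $z(H)^ng(H)$ with error $\ep/2$. We then apply $z(H)^{-n}$ with error at most $\ep/2$, at cost $O(nd^2)$.
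\end{proof}

\section{Applications}
\label{sec:appl}

We begin with the problem raised in \cite{ACCGL}.

\begin{cor}[Time reversal]\label{cor:rev}
For every $\eta>0$ there are $\ep_1>0$ and $d_0$ with the following property. Let $t>0$, $d\ge d_0$ and $0<\ep\le\ep_1\min(1,t)$. The optimal total forward evolution time $T$ for implementing $e^{itH}$ with error $\ep$, for all $\|H\|\le1$, satisfies
\[
(1-\eta)\,t\,d^2\le T\le t\,(d^2-1).
\]
The same holds if the queries are uncontrolled and $H$ is promised to be traceless.
\end{cor}

\begin{proof}
The upper bound is \eqref{reverse}. In both settings the algorithm is accurate for all $\|H\|\le1/2$. In the second one this is because subtracting $d^{-1}(\tr H)\id$ from $H$ changes the queries and the target only by global phases.

For $g(x)=e^{ix}$ on $I=[-\frac12,\frac12]$ we have $K_g(x,y)=-\int_0^1e^{-is(x-y)}\rd s$, so $\delta(g)=1$. Take $\ep_0$ and $d_0$ from Theorem~\ref{thm:main}(ii), and put $\ep_1=\ep_0/2$.

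Suppose first that $t\ge1$ and that the error is at most $\ep_0$. Running the algorithm on $H/t$ implements $e^{iH}$ for $\|H\|\le1/2$ at cost $T/t$. Hence $T/t\ge(1-\eta)d^2$. If $t<1$, repeat the algorithm $k=\lceil1/t\rceil$ times. This reverses the evolution for time $kt\ge1$, with error $k\ep\le\ep_0$ and cost $kT$, and the first case applies.
\end{proof}

The factor $\min(1,t)$ is necessary, since doing nothing has error at most $t$.

For the next application we use Loewner's theorem \cite{Bhatia,Simon}. For a real $f\in C^1(I)$, it says that the following are equivalent:
\begin{itemize}
\item $f$ is operator monotone on $I$;
\item the kernel $f[x,y]$ is positive semidefinite;
\item $f$ extends from the interior of $I$ to a holomorphic function on the lower half-plane with $\operatorname{Im}f\le0$.
\end{itemize}

\begin{cor}[Functions of the Hamiltonian]\label{cor:loewner}
Let $f\in C^1(I)$ be real and let $g_t=e^{-itf}$.
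\begin{itemize}
\item[(a)] If $f$ is operator monotone, then $C_d(g_t,\ep)\le(5+r^2)\,t\,\|f'\|_\infty/\ep$ for all $t>0$ and all $d$.
\item[(b)] If $f$ is not operator monotone, then for every sufficiently small $t>0$ we have $C_d(g_t,\ep)=\Theta(d^2)$ for every sufficiently small fixed $\ep$.
\item[(c)] Statement (b) holds for every $t>0$ if, in addition, $f$ extends holomorphically to the lower half-plane, continuously up to the interior of $I$.
\end{itemize}
\end{cor}

\begin{proof}
We have
\[
K_{g_t}(x,y)=f[x,y]\int_0^te^{is(f(x)-f(y))}\rd s .
\]
The integral is a positive semidefinite kernel, so (a) follows from the Schur product theorem. Since $K_{g_t}/t\to f[x,y]$ as $t\to0$, (b) follows as well.

For (c), suppose that $\delta(g_t)=0$. By \eqref{approx} with $\tau=1$, the functions $P_M\circ c$ converge to $g_t$ uniformly on $I$. They are holomorphic and bounded by $1$ in the lower half-plane. Any point of that half-plane lies in a bounded Jordan domain whose boundary meets the real axis exactly in a segment interior to $I$. On this domain $P_M\circ c-e^{-itf}$ is bounded uniformly in $M$, so it tends to zero by the two-constants theorem. Hence $|e^{-itf}|\le1$ in the lower half-plane, that is, $\operatorname{Im}f\le0$. Then $f$ is operator monotone, a contradiction.
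\end{proof}

For instance, let $I\subset(0,\infty)$. The Hamiltonians $\sqrt H$, $\log H$ and $-H^{-1}$ can be simulated at dimension-free cost. For every $t>0$, the Hamiltonians $e^H$, $H^p$ with $p>1$, and all real polynomials in $H$ of degree at least two cost $\Theta(d^2)$.

\begin{cor}[Fractional powers]
Let $U$ be an unknown unitary whose spectrum lies in a fixed, arbitrarily short arc around $1$. Let $p$ be a real number that is not a nonnegative integer. For every sufficiently small fixed error, implementing $U^p$ takes $\Theta(d^2)$ controlled forward queries.
\end{cor}

\begin{proof}
Let $g=c^{\,p}$, with the principal branch. If $\delta(g)=0$, then \eqref{approx} gives polynomials, bounded by $1$ on the disc, that converge to $z^p$ uniformly on the arc. By the two-constants theorem they converge to $z^p$ on the disc slit along $(-1,0]$. By Montel's theorem a subsequence converges to a holomorphic function on the whole disc. This forces $p$ to be a nonnegative integer. Hence $\delta(g)>0$, and Theorem~\ref{thm:main} applies.
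\end{proof}

With access to $U^{-1}$, the same task has a cost independent of $d$ \cite{SMM,GSLW}.

\section{Conclusions}
\label{sec:concl}

We have classified the $C^1$ eigenvalue transformations of an unknown Hamiltonian or unitary under forward access. At small fixed error, the cost is bounded when the Pick kernel is positive semidefinite, and it is $\Theta(d^2)$ otherwise. For continuous-time reversal the leading constant is $1$, so the group-averaging sequence \eqref{reverse} is asymptotically optimal, even among algorithms with ancillas and controlled queries. It remains to find the sharp constant for general $g$, the largest error at which the lower bound holds, and the optimal joint dependence on $d$ and $\ep$.

\section*{Appendix A: Uncontrolled queries and traceless Hamiltonians}

Uncontrolled evolution does not reveal the trace of $H$, so in that setting it is natural to promise $\tr H=0$. Assume that $0$ is in the interior of $I$. We show that the dichotomy persists in the continuous model with all $\Pi_j=\id$: at small fixed error, the cost is bounded if $\delta(g)=0$ and is $\Theta(d^2)$ otherwise.

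For the upper bounds we use the controlization technique of \cite{DNSM}. Put $\widetilde V=V\otimes(\id-\Pi)+\id\otimes\Pi$ for each Weyl operator $V$. If $\tr H=0$, then \eqref{weyl} gives
\[
\frac1{d^2}\sum_V\widetilde V(H\otimes\id)\widetilde V^\dagger=H\otimes\Pi .
\]
By the Lie--Trotter formula, a controlled query is approximated to any accuracy by uncontrolled queries of the same total duration. So parts (i) and (iii) of Theorem~\ref{thm:main} hold up to a factor of two.

For the lower bound, take $y_j$, $w_j$ and $\delta_0$ as in the proof of Theorem~\ref{thm:main}(ii). Fix a small $\nu>0$ and use multiplicities with $n_j/d\to\nu|w_j|$. Fill the remaining $n_0$ diagonal entries of $H_d$ with the common value that makes $\tr H_d=0$. Its modulus is at most $\nu r/(1-\nu)+o(1)$, so for small $\nu$ all eigenvalues stay in a fixed compact interval interior to $I$. On this last block, let the diagonal entries of $\Theta_d$ be the $n_0$-th roots of unity. They sum to zero, so the block does not contribute to \eqref{Q}, and $\mQ_g(H_d)\to-\nu^2\delta_0$.

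Let $H\in\Omega_d$. The matrix $H'=H-d^{-1}(\tr H)\id$ is traceless, and it is admissible for large $d$. An uncontrolled algorithm implements the same channel for $H$ and for $H'$, while $\|g(H)-g(H')\|\le\|g'\|_\infty/\sqrt d$. An algorithm with error at most $\ep_0/2$ on traceless matrices therefore has infidelity at most $\ep_0$ on $\Omega_d$ for large $d$. Proposition~\ref{prop:lower} with $\eta=\nu^2\delta_0/2$ gives $T\ge\frac12\nu^2\delta_0d^2$.

\end{document}
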